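\documentclass[12pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Counting the unstable modes of the excited self-similar blowup solutions to the corotational wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $n$-th excited self-similar corotational wave map $f_n$ from $\R^{1+3}$ to the three-sphere has exactly $n$ unstable modes, apart from the gauge mode, and no neutral ones. This holds for every $n\ge1$ and confirms the count predicted by Bizo\'n. We deduce that $f_n$ is determined by its nodal number and that it is nonlinearly stable with codimension exactly $n$. In particular, the solution $f_1$, which is observed numerically at the threshold for blowup, has a stable manifold of codimension one. The profiles are not known in closed form and the spectral problem is not self-adjoint. We enclose the profiles by explicit comparison functions, uniformly in $n$, and use these bounds to extend Sturm's oscillation theory into the non-self-adjoint range. No computer assistance is needed.
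\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(N,h)$ be a Riemannian manifold and $\eta$ the Minkowski metric. \emph{Wave maps} $U:\R^{1+d}\to N$ are the critical points of the action
\[ S(U)=\int_{\R^{1+d}}\eta^{\mu\nu}\,\partial_\mu U^a\,\partial_\nu U^b\,h_{ab}\circ U . \]
They appear in physics as nonlinear sigma models and serve as a simple model for critical phenomena in gravitational collapse. Small data disperse, whereas large data may form singularities. Besides the generic singularity, one would therefore like to understand the solutions which separate these two regimes.

We consider $d=3$, $N=\mathbb S^3$, and \emph{corotational} maps $U(t,r\omega)=(\sin u(t,r)\,\omega,\cos u(t,r))$, $\omega\in\mathbb S^2$. The equation then reads
\begin{equation}\label{eq:u}
\partial_t^2u-\partial_r^2u-\frac2r\partial_ru+\frac{\sin(2u)}{r^2}=0,\qquad u(t,0)=0 .
\end{equation}
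Self-similar solutions $u(t,r)=f(\rho)$, $\rho=r/(T-t)$, in the backward light cone of $(T,0)$ are governed by
\begin{equation}\label{eq:ss}
(1-\rho^2)(\rho^2f_\rho)_\rho=\sin(2f),\qquad f(0)=0 .
\end{equation}

\begin{definition}
A \emph{profile} is a solution $f\in C^\infty([0,1])$ of \eqref{eq:ss} with $f_\rho(0)>0$. Its \emph{nodal number} is the number of points in $(0,1)$ at which $f=\pi/2$.
\end{definition}

Up to sign, every nonzero smooth solution of \eqref{eq:ss} is a profile. Shatah \cite{Sha} found the first one, and Turok and Spergel \cite{TS} gave its closed form $f_0=2\arctan\rho$. Bizo\'n \cite{Biz00} proved that there is a profile $f_n$ of every nodal number $n\ge0$. For $n\geq1$ no closed form is known. The simulations in \cite{BCT,LHI} indicate that $f_0$ describes generic blowup, and that the threshold between blowup and dispersion is a stable manifold of $f_1$ of codimension one; see also \cite{BBM}.

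To study stability we insert $u=f(\rho)+(T-t)^{-\lambda}v(\rho)$ into \eqref{eq:u} and linearize. This gives
\begin{equation}\label{eq:mode}
\mathcal T(\lambda)v:=(1-\rho^2)v_{\rho\rho}+\Big(\frac2\rho-2(\lambda+1)\rho\Big)v_\rho-\lambda(\lambda+1)v-\frac{2\cos(2f)}{\rho^2}v=0 .
\end{equation}

\begin{definition}
A number $\lambda\in\mathbb C$ is an \emph{eigenvalue} of $f$ if \eqref{eq:mode} has a nonzero solution $v\in C^\infty([0,1])$.
\end{definition}

Varying $T$ produces the gauge eigenvalue $\lambda=1$, with $v=\rho f_\rho$. Any other eigenvalue with $\Re\lambda\ge0$ obstructs asymptotic stability. For $\Re\lambda>1$ the problem is equivalent to a self-adjoint one, and Bizo\'n \cite{Biz00} used Sturm's theorem to find $n$ eigenvalues of $f_n$ there; see \cite{DA} for the operator theory. This argument says nothing about the strip $0\le\Re\lambda<1$, in which the eigenvalues are resonances and need not be real.

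The strip is a difficult region even for the explicit solution $f_0$. After the numerical work \cite{Biz05} and the conditional stability theory \cite{Don11,DSA}, it was cleared by Costin, Donninger and Xia \cite{CDX}; see also \cite{CDG}. These proofs rest on the rational form of the potential. For the excited profiles, to our knowledge, only numerical evidence has been available, even for $n=1$. For related equations one can prove stability of non-explicit profiles with some finite codimension \cite{Kim,AKS}, but such arguments do not determine that codimension. Our main result settles the question for all excited profiles.

\begin{theorem}\label{th:spectrum}
Let $f$ be a profile with nodal number $n\ge1$. Its eigenvalues in the half-plane $\Re\lambda\ge0$ are $\lambda_0=1$ and exactly $n$ further numbers, which are real and satisfy
\[ 2<\lambda_1<\dots<\lambda_n . \]
All of them are simple zeros of the Wronskian \eqref{eq:W}.
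\end{theorem}

We follow the strategy which Biernat and Donninger \cite{BD} introduced for the harmonic map heat flow, and which was carried to higher dimensions in \cite{AKS}. One does not need a formula for the profile. It is enough to enclose it rigorously by explicit functions, and to feed the resulting bounds on the potential into an oscillation count that starts from the gauge mode. In \cite{BD} the enclosure comes from a Chebyshev approximation and interval arithmetic. Since we have infinitely many profiles, we use instead a few low-degree comparison functions that work for all of them. The outcome is as follows.

\begin{proposition}\label{prop:bounds}
Let $f$ be a profile with nodal number $n\geq1$, and let $\rho_1$ be the first point with $\cos f=\frac13$. Then:
\begin{enumerate}
\item All solutions of $f=\pi/2$ in $(0,1)$ lie in $(0,\frac5{27})$. In particular $\rho_1<\frac5{27}$.
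\item On $(0,\rho_1]$ we have $\frac12\sin f\le\rho\sqrt{1-\rho^2}\,f_\rho\le\sin f$.
\item On $[\rho_1,1]$ we have $\cos(2f)\le-0.65$, and $(1+\rho)^2\rho^{-2}\cos(2f)$ is increasing.
\end{enumerate}
\end{proposition}

The problem in \cite{BD} is self-adjoint, and ours is not. The new ingredient is a pair of multiplier estimates, one on each side of $\rho_1$. They rule out non-real eigenvalues in the strip and show that the Pr\"ufer angle crosses multiples of $\pi$ in the same direction as in the self-adjoint range. The count is then completed by a relation between $\lambda=0$ and $\lambda=2$. It also gives uniqueness, which justifies the notation $f_n$.

\begin{theorem}\label{th:unique}
For each $n\ge0$ there is exactly one profile $f_n$ with nodal number $n$.
\end{theorem}

For the nonlinear result, regard $\psi=u/r$ as a radial function of $z\in\R^5$. Given $T>0$, set
\begin{equation}\label{eq:sim}
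\tau=\log\frac T{T-t},\qquad \xi=\frac z{T-t},\qquad \Psi(\tau,\xi)=\big((T-t)\psi,\ (T-t)^2\partial_t\psi\big).
\end{equation}
Then $f_n$ becomes the stationary solution $\Psi^*=(f_n/\rho,\ \partial_\rho f_n)$, where $\rho=|\xi|\le1$. With $B_R\subset\R^5$ the ball of radius $R$, let
\[ \mathcal H=H^3_{\rm rad}(B_1)\times H^2_{\rm rad}(B_1),\qquad \mathcal X=H^4_{\rm rad}(B_2)\times H^3_{\rm rad}(B_2), \]
and fix any smooth radial extension of $\Psi^*$ to $\overline{B_2}$. By a solution in the cone $\{r\le T-t\}$ we mean a mild solution $\Psi\in C([0,\infty),\mathcal H)$ of the system \eqref{eq:sys} below.

\begin{theorem}\label{th:nonlinear}
Let $n\ge1$. There are $\delta,\omega>0$, a neighborhood $\mathcal U$ of $\Psi^*$ in $\mathcal X$, and a Lipschitz graph $\Sigma\subset\mathcal U$ of codimension $n$ through $\Psi^*$, such that the following are equivalent for real data $(\psi,\partial_t\psi)|_{t=0}\in\mathcal U$.
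\begin{enumerate}
\item The data belong to $\Sigma$.
\item For some $T\in[1-\delta,1+\delta]$ the solution exists in the cone $\{r\le T-t\}$ and satisfies $\sup_{\tau\geq0}\|\Psi(\tau)-\Psi^*\|_{\mathcal H}\le\delta$.
\end{enumerate}
In this case $T$ is unique and depends Lipschitz continuously on the data, and
\[ \|\Psi(\tau)-\Psi^*\|_{\mathcal H}\lesssim e^{-\omega\tau}\,\big\|(\psi,\partial_t\psi)|_{t=0}-\Psi^*\big\|_{\mathcal X}. \]
In particular, $(T-t)\partial_ru(t,0)\to\partial_\rho f_n(0)>0$ as $t\to T-$.
\end{theorem}

For $n=1$ the hypersurface $\Sigma$ divides $\mathcal U$ into two parts. Thus the stable manifold postulated in \cite{BCT} exists and has the predicted codimension. The simulations also suggest that data on one side disperse, while data on the other side blow up via $f_0$. This is a question about the dynamics far from $f_1$, and we do not address it. Nor do we consider perturbations that break the corotational symmetry.

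\section{Bounds on the self-similar solutions}\label{sec:bounds}

\noindent Throughout Sections \ref{sec:bounds} and \ref{sec:linear} we use the variables
\[ \rho=\tanh x,\qquad s=\sinh x,\qquad c=\cosh x,\qquad \eps=f-\frac\pi2,\qquad \varphi=sf', \]
and a prime denotes $d/dx$. Equation \eqref{eq:ss} takes the two equivalent forms
\begin{equation}\label{eq:ssx}
(s^2f')'=\sin(2f)=-\sin(2\eps),\qquad s\varphi'=-c\varphi+\sin(2f).
\end{equation}
The proof of Proposition \ref{prop:bounds} has three steps.
\begin{enumerate}
\item An approximate solution of the equation linearized at $\pi/2$ confines the zeros of $\eps$ to a small neighborhood of the origin.
\item An approximate orbit in the $(f,\varphi)$-plane bounds the first arc of $f$, and with it all later oscillations.
\item These two bounds give the monotonicity of the weighted potential.
\end{enumerate}

\subsection{Elementary properties}

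By Lemma \ref{lem:local}, for each $A>0$ there is a unique solution $f=f(\cdot\,;A)$ of \eqref{eq:ssx} with $f=Ax+O(x^3)$. It exists for all $x>0$ because the sine is bounded. Inserting a power series gives
\begin{equation}\label{eq:taylor}
f=Ax-\tfrac2{15}(A+A^3)x^3+O(x^5),\qquad \frac{\varphi}{\sin f}=1-\frac{1+A^2}{10}x^2+O(x^4).
\end{equation}
By \eqref{eq:ssx} we have $|f'|\le x/s^2$. Hence $\ell(A):=\lim_{x\to\infty}f(x;A)$ exists, and the convergence is uniform in $A$. Moreover,
\begin{equation}\label{eq:energy}
\big(\tfrac12\varphi^2-\sin^2f\big)'=-\frac cs\varphi^2 .
\end{equation}
The bracket starts at zero and decreases, so $0<f<\pi$ for $x>0$ and $0<\ell(A)<\pi$. A profile satisfies $\sin(2f)=0$ at $\rho=1$. Together with Lemma \ref{lem:local}, this shows that
\begin{equation}\label{eq:profile}
f(\cdot\,;A)\text{ is a profile if and only if }\ell(A)=\pi/2 .
\end{equation}
All zeros of $\eps$ in $(0,\infty)$ are simple, since $\eps\equiv0$ solves \eqref{eq:ssx}.

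\subsection{Estimate for the last zero}

\begin{lemma}\label{lem:zero}
For every $A>0$ the function $\eps$ has at most one zero with $\rho\in[\frac5{27},1)$. If $f$ is a profile, it has none.
\end{lemma}

\begin{proof}
Otherwise $Z=\rho\eps$ has consecutive zeros $\frac5{27}\le\alpha<\beta\le1$ and is smooth on $[\alpha,\beta]$. The equation for $\eps$ is odd, so we may assume $Z>0$ on $(\alpha,\beta)$. There
\[ Z_{\rho\rho}=-\frac{\sin(2\eps)}{\rho(1-\rho^2)}>-\frac{2Z}{\rho^2(1-\rho^2)} . \]
The approximate solution $\widetilde Z=(1-\rho)(\rho-\frac5{27})$ has a remainder of one sign,
\[ \widetilde Z_{\rho\rho}+\frac{2\widetilde Z}{\rho^2(1-\rho^2)}=-\frac{2(\rho-\frac13)^2(\rho+\frac53)}{\rho^2(1+\rho)}\le0 . \]
Hence $Z_\rho\widetilde Z-Z\widetilde Z_\rho$ is strictly increasing on $[\alpha,\beta]$. But it is nonnegative at $\alpha$ and nonpositive at $\beta$.
\end{proof}

In particular, nodal numbers are finite. For the rest of this section $f$ is a profile with nodal number $n\ge1$. We denote the zeros of $\eps$ by $z_1<\dots<z_n$ and put $x_1=\operatorname{artanh}\rho_1<z_1$. Lemma \ref{lem:zero} proves part (1) of Proposition \ref{prop:bounds} and gives
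\begin{equation}\label{eq:small}
e^{2x}<\tfrac{16}{11},\qquad s<0.19,\qquad c<1.02\qquad\text{for }0<x\le z_n .
\end{equation}

\subsection{Estimates on the first arc}

By \eqref{eq:ssx}, $f'>0$ on $(0,z_1]$. Since $\eps\to0$ at infinity, $f'$ has a first zero $\bar z>z_1$.

\begin{lemma}\label{lem:arc}
Let $Q=\varphi/\sin f$. Then
\[ Q^2<1-\tfrac12(1-\cos f)^2\ \text{ on }(0,\bar z),\qquad Q>\tfrac12\ \text{ on }(0,x_1]. \]
Furthermore, $\cos(2\eps)\ge0.65$ on $[x_1,\infty)$.
\end{lemma}

\begin{proof}
On $(0,\bar z)$ we have $Q>0$, and $\sigma=1-\cos f\in(0,2)$ is increasing. From \eqref{eq:ssx},
\[ sQ'=-cQ+(2-Q^2)\cos f,\qquad s\sigma'=Q\sigma(2-\sigma). \]
By \eqref{eq:taylor} both bounds on $Q$ hold for small $x$. At a first point with $Q^2=1-\sigma^2/2$ we would have $cQ>Q^2$, and therefore
\[ \frac{d}{d\sigma}\Big(Q^2+\frac{\sigma^2}2\Big)<\frac{2\big[-Q^2+(2-Q^2)(1-\sigma)\big]}{\sigma(2-\sigma)}+\sigma=-\frac{2(1-\sigma)^2}{2-\sigma}\le0 . \]
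This is impossible. At a first point of $(0,x_1]$ with $Q=\frac12$ we would have $sQ'\ge-\frac c2+\frac7{12}>0$, which is also impossible.

The upper bound forces $\sigma<\sqrt2$ on $(0,\bar z)$. Thus $0\le\sin\eps\le\sqrt2-1$ on $[z_1,\bar z]$. By \eqref{eq:energy}, $\frac12\varphi^2+\sin^2\eps$ is decreasing, and $\varphi(\bar z)=0$. So $|\sin\eps|\le\sqrt2-1$ for all $x\ge z_1$, which gives $\cos(2\eps)\ge4\sqrt2-5>0.65$. On $[x_1,z_1]$ we have $\cos(2\eps)\ge\frac79$.
\end{proof}

Since $\varphi=\rho\sqrt{1-\rho^2}f_\rho$, this proves part (2) and the first half of part (3).

\subsection{Estimate for the potential}

Put
\[ V=\frac{2\cos(2f)}{s^2},\qquad q=-V=\frac{2\cos(2\eps)}{s^2}. \]
As $e^x/s=(1+\rho)/\rho$, the next lemma completes the proof of Proposition \ref{prop:bounds}.

\begin{lemma}\label{lem:pot}
On $[x_1,\infty)$ we have $q>0$ and $-q'/q>2$.
\end{lemma}

\begin{proof}
Positivity follows from Lemma \ref{lem:arc}. Moreover,
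\[ -\frac{q'}q-2=\frac{2e^{-x}}s(1-\Lambda),\qquad \Lambda:=-e^x\varphi\tan(2\eps), \]
so we must show $\Lambda<1$. On $[x_1,z_1]$ we have $0<\varphi\le1$ and $|\tan(2\eps)|\le\sqrt{32}/7$. Hence \eqref{eq:small} gives $\Lambda^2\le\frac{16}{11}\cdot\frac{32}{49}=\frac{512}{539}<1$.

Suppose that $\Lambda$ first reaches $1$ at some $x>z_1$. Then $\Lambda'(x)\ge0$. By oddness we may assume $\eps(x)>0>\varphi(x)$. Write $S=\sin(2\eps(x))$ and $C=\cos(2\eps(x))$. Then $C\ge0.65$, $S^2\le0.5775$, and $|\varphi|=e^{-x}C/S$. By \eqref{eq:ssx},
\[ 0\le s\Lambda'=s-c+\frac S{|\varphi|}-\frac{2|\varphi|}{SC}=e^{-x}\Big(\frac{e^{2x}S^2}C-1-\frac2{S^2}\Big), \]
that is,
\begin{equation}\label{eq:contact}
\frac{e^{2x}S^4}{C}\ge2+S^2 .
\end{equation}
This implies $e^{2x}\ge0.65\cdot2.5775/0.5775^2>5$, so $x>z_n$.

Consequently $\eps>0$ on $[x,\infty)$. The function $m=-s^2\eps'$ is positive at $x$ and satisfies $m'=\sin(2\eps)>0$. Thus $\eps$ decreases on $[x,\infty)$ and $m(t)\le m(x)+2\eps(x)(t-x)$ for $t\geq x$. We integrate $-\eps'=m/s^2$ over $[x,\infty)$ and obtain
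\[ \eps(x)\le m(x)(\coth x-1)-2\eps(x)\log(1-e^{-2x})\le e^{-x}|\varphi(x)|+\tfrac12\eps(x), \]
because $\log\frac54<\frac14$. Hence $e^{-x}C/S=|\varphi|\ge\frac12e^x\eps\ge\frac14e^xS$, or $e^{2x}S^2/C\le4$. Now \eqref{eq:contact} gives $4S^2\ge2+S^2$, which contradicts $S^2\le0.5775$.
\end{proof}

\section{Linear stability of $f_n$}\label{sec:linear}

\noindent In this section we prove Theorems \ref{th:spectrum} and \ref{th:unique}. We first write \eqref{eq:mode} as a Schr\"odinger equation. We then attach a real quantity $\mathcal G$ to the solutions which are regular at either endpoint, and show that it has opposite signs for the two of them. Finally, we count the real eigenvalues.

\subsection{The fundamental solutions}

Let $f$ be a profile. As in \cite{Biz00}, we set
\[ k=\lambda-1,\qquad v=\frac{(\cosh x)^k}{\rho}\,y(x), \]
which turns \eqref{eq:mode} into
\begin{equation}\label{eq:y}
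y''=(V+k^2)y,\qquad x>0 .
\end{equation}
Near $x=0$ the function $V-2/x^2$ is even and analytic, and the Frobenius exponents are $2$ and $-1$. Let $y_-(x,k)=x^2(1+O(x^2))$ be the regular solution. It is an entire, even function of $k$, and the corresponding $v$ is odd and analytic near $\rho=0$.

Near infinity put $\zeta=e^{-2x}=\frac{1-\rho}{1+\rho}$. By Lemma \ref{lem:local}, $V=\sum_{m\ge1}V_m\zeta^m$ is analytic at $\zeta=0$, and $V_1=-8$. The ansatz $y=e^{-kx}g$, $g=\sum_{m\geq0}g_m\zeta^m$, leads to
\begin{equation}\label{eq:rec}
4m(m+k)g_m=\sum_{l=1}^mV_l\,g_{m-l}.
\end{equation}
We choose $g_0=1+k$ and $g_1=-2$, and call the resulting solution $y_+$. Thus
\begin{equation}\label{eq:jost}
y_+(x,k)=e^{-kx}g(\zeta,k),\qquad g(\zeta,k)=1+k-2\zeta+O(\zeta^2).
\end{equation}
By Frobenius theory, $g$ is jointly analytic for small $\zeta$ and $\Re k>-2$. Both $y_+(\cdot,1)$ and $y_+(\cdot,-1)$ are decaying solutions of the same equation. Comparing leading terms, we find
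\begin{equation}\label{eq:dual}
y_+(\cdot,-1)=-y_+(\cdot,1).
\end{equation}

\begin{lemma}\label{lem:frob}
Let $\Re k\ge-1$. If $y$ is a multiple of $y_+$, then $v$ is analytic at $\rho=1$. For any other solution $y$ of \eqref{eq:y}, the function $v$ is not of class $H^3$ near $\rho=1$.
\end{lemma}

\begin{proof}
We have $v=\rho^{-1}(\frac{1+\zeta}2)^ke^{kx}y$. The equation for $e^{kx}y$ has the exponents $0$ and $-k$ at $\zeta=0$. For $k\notin\{0,-1\}$ a second solution has leading term $\zeta^{-k}$, which is not in $H^3$ because $\Re(-k)\le1$. For $k=0$ it contains $\log\zeta$. For $k=-1$ the case $m=1$ of \eqref{eq:rec} forces $g_0=0$, so a second solution contains $\zeta\log\zeta$.
\end{proof}

The eigenvalues with $\Re\lambda\ge0$ therefore correspond to the zeros of
\begin{equation}\label{eq:W}
\mathcal W(k)=y_-y_+'-y_-'y_+
\end{equation}
in $\Re k\ge-1$. If $\Re k>0$, an eigenfunction decays exponentially, so $k^2$ and hence $k$ are real. It remains to understand the strip
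\begin{equation}\label{eq:strip}
k=-a+ib,\qquad 0\le a\le1,\qquad b\in\R .
\end{equation}
For $y=y_\pm$ we define, with a dot denoting $\partial_k$,
\[ Y=y'+ky,\qquad \mathcal D=\begin{cases}b^{-1}\Im(\bar yY),&b\ne0,\\ y\dot Y-\dot yY=y\dot y'-\dot yy'+y^2,&b=0.\end{cases} \]
Since $y(x,\bar k)=\overline{y(x,k)}$, the function $\mathcal D$ is continuous in $k$. For $n\geq1$ and $x\ge x_1$ we put
\[ \mathcal G=\frac{|Y|^2}q+\mathcal D , \]
and write $\mathcal G_\pm$ for the value of this quantity at $x=x_1$ when $y=y_\pm$.

\subsection{Estimate near the light cone}

Differentiating along a null direction to gain decay at the horizon is familiar from the red-shift estimates of \cite{DR}. Here we use the weight $1/q$, which removes the cross term exactly.

\begin{lemma}\label{lem:outer}
If $n\geq1$, then $\mathcal G_+\le0$ in the strip \eqref{eq:strip}.
\end{lemma}

\begin{proof}
By continuity in $k$ we may assume $a<1$ and $b\ne0$. We have $y'=Y-ky$ and $Y'=kY-qy$. Hence
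\[ (\bar yY)'=|Y|^2-q|y|^2+2ib\,\bar yY,\qquad (|Y|^2)'=-2a|Y|^2-2q\Re(\bar yY). \]
The first identity gives $\mathcal D'=2\Re(\bar yY)$. By Lemma \ref{lem:pot},
\[ \mathcal G'=\Big(-\frac{q'}q-2a\Big)\frac{|Y|^2}q\ge0\qquad\text{on }[x_1,\infty). \]
From \eqref{eq:jost} we get $y_+=O(e^{ax})$ and $Y=O(e^{(a-2)x})$, while $q\sim8e^{-2x}$. So $\mathcal G=O(e^{(2a-2)x})$ tends to zero at infinity.
\end{proof}

\subsection{Estimate near the center}

On $(0,x_1]$ the potential changes sign. There we use an identity of Rellich--Morawetz type and the fact that the interval is short.

\begin{lemma}\label{lem:inner}
If $n\geq1$, then $\mathcal G_->0$ in the strip \eqref{eq:strip}.
\end{lemma}

\begin{proof}
Let $y=y_-$ and
\[ I=\int_0^x|y|^2,\qquad R=\Re(\bar yy'),\qquad E=|y'|^2-(V+a^2-b^2)|y|^2 . \]
Equation \eqref{eq:y} gives
\[ \Im(\bar yy')=-2abI,\qquad R'=|y'|^2+(V+a^2-b^2)|y|^2,\qquad E'=8a^2b^2I-V'|y|^2 . \]
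In particular $\mathcal D=|y|^2-2aI$, which extends to $b=0$ by continuity. The function $M=sE-cR+\frac12s|y|^2$ vanishes at $x=0$. Since $-(s^2V)'=4\sin(2f)f'$, it satisfies
\begin{equation}\label{eq:mor}
M'=\Big[\frac{4\sin(2f)f'}s+2c(b^2-a^2)+\frac c2\Big]|y|^2+8a^2b^2sI .
\end{equation}

On $(0,x_1]$ we have $\frac12\sin f\le\varphi\le\sin f$ by Lemma \ref{lem:arc}. The upper bound shows that $(\sin f)/s$ is decreasing. With $s_1=\sinh x_1$, the lower bound then gives
\[ \frac{4\sin(2f)f'}s\ge4\cos f\,\frac{\sin^2f}{s^2}\ge\frac{32}{27s_1^2}. \]
By \eqref{eq:small}, $\frac32cs_1^2<0.06<\frac{32}{27}-\frac{10}9$. So the bracket in \eqref{eq:mor} is at least $2b^2+10/(9s_1^2)$.

From now on everything is evaluated at $x_1$, where $q=14/(9s_1^2)$. Integration of \eqref{eq:mor} yields
\begin{equation}\label{eq:I}
(q+2b^2)I\le\tfrac75M .
\end{equation}
Let $E_0=|y'|^2+(q+b^2)|y|^2>0$. Then
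\[ E\le E_0,\qquad |R|\le\frac{E_0}{2\sqrt q}\le0.41s_1E_0,\qquad |y|^2\le\tfrac9{14}s_1^2E_0 , \]
and therefore $M\le(1+0.41\cdot1.02+\frac9{28}0.19^2)s_1E_0\le1.45s_1E_0$. Finally,
\[ |Y|^2=|y'|^2+(a^2+b^2)|y|^2-2aR-4ab^2I . \]
Using \eqref{eq:I} and $a\leq1$, we conclude that
\begin{align*}
q\,\mathcal G_-&=E_0+a^2|y|^2-2aR-2a(q+2b^2)I\\
&\ge(1-0.82s_1-4.06s_1)E_0\ge(1-5s_1)E_0 .
\end{align*}
This is positive because $s_1<0.19$.
\end{proof}

\begin{lemma}\label{lem:real}
If $n\geq1$, then all zeros of $\mathcal W$ in $\Re k\ge-1$ are real.
\end{lemma}

\begin{proof}
Only the strip needs to be considered. If $b\ne0$ and $y_-=\gamma y_+$, then $\mathcal G_-=|\gamma|^2\mathcal G_+$. This contradicts Lemmas \ref{lem:outer} and \ref{lem:inner}.
\end{proof}

\subsection{Counting the real eigenvalues}

In this subsection $k$ is real and $n\geq0$. The point $x_1$, at which $\cos f$ first equals $\frac13$, is also defined for $n=0$. Introduce Pr\"ufer variables by
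\[ (y_\pm,y_\pm')=r_\pm(\sin\theta_\pm,\cos\theta_\pm),\qquad r_\pm>0 . \]
Both angles solve $\theta'=\cos^2\theta-(V+k^2)\sin^2\theta$, so they cross multiples of $\pi$ upwards as $x$ increases. We normalize $\theta_-\in(0,\pi)$ for small $x$. For $k>-1$ we normalize $\theta_+\in(0,\pi)$ for large $x$. Since $(y_+,y_+')$ is analytic in $k>-2$ and never zero, $\theta_+$ extends analytically across $k=-1$. Put
\[ \Theta(k)=\theta_-(x_1,k)-\theta_+(x_1,k),\qquad\text{so that}\qquad \mathcal W=r_-r_+\sin\Theta . \]

\begin{lemma}\label{lem:values}
We have $\Theta(0)=n\pi$ and $\Theta(-1)=\Theta(1)+\pi$. For large $k$ we have $\Theta(k)\in(-\pi,0)$.
\end{lemma}

\begin{proof}
The gauge mode corresponds to $y_0=s^2f'$. It solves \eqref{eq:y} with $k=0$ and is a multiple of both $y_-$ and $y_+$. Since $y_0'=-\sin(2\eps)$ and $|\eps|<\pi/2$, the function $y_0$ is positive up to the first zero of $\eps$, or everywhere if $n=0$. It is strictly monotone on each of the $n$ intervals $(z_1,z_2),\dots,(z_n,\infty)$, and by Rolle's theorem it vanishes on each of them. So $y_0$ has exactly $n$ zeros. The difference $\theta_--\theta_+$ is a constant multiple of $\pi$, and for large $x$ we have $\theta_-\in(n\pi,(n+1)\pi)$. Hence $\Theta(0)=n\pi$.

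By \eqref{eq:jost} there is $\zeta_0=e^{-2X}$ such that, for $k$ near $-1$, the function $g(\cdot,k)$ is strictly decreasing on $[0,\zeta_0]$ and negative at $\zeta_0$. For $k$ slightly larger than $-1$ we have $g(0,k)>0$. Then $y_+$ has exactly one zero in $(X,\infty)$, so $\theta_+(X,k)\in(-\pi,0)$. On the other hand, $y_+(\cdot,1)>0$ on $[X,\infty)$ by \eqref{eq:dual}, so $\theta_+(X,1)\in(0,\pi)$. Letting $k\downarrow-1$ and using \eqref{eq:dual} again, we get $\theta_+(X,-1)=\theta_+(X,1)-\pi$. The Pr\"ufer equation is $\pi$-periodic and even in $k$, so the same relation holds at $x_1$. Since $\theta_-$ is even in $k$, the second claim follows.

Finally, $V$ is bounded below. For large $k$ the solution $y_-$ is thus positive and increasing, while $y_+$ is positive and decreasing. This gives $0<\theta_-<\pi/2<\theta_+<\pi$.
\end{proof}

\begin{lemma}\label{lem:cross}
We have $\dot\Theta(k)<0$ for $k>0$. If $n\ge1$, the same holds at every $k\in[-1,0]$ with $\Theta(k)\in\pi\mathbb Z$.
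\end{lemma}

\begin{proof}
For $y=y_\pm$ we have $r_\pm^2\dot\theta_\pm=\dot yy'-y\dot y'=y^2-\mathcal D$, and $(y\dot y'-\dot yy')'=2ky^2$. For $k>0$ this gives
\[ r_-^2\dot\theta_-=-2k\int_0^{x_1}y_-^2<0,\qquad r_+^2\dot\theta_+=2k\int_{x_1}^\infty y_+^2>0 . \]
If $k\in[-1,0]$ and $y_-=\gamma y_+$, then $r_-^2=\gamma^2r_+^2$, and the terms $y^2$ and $Y^2/q$ cancel in the difference. Hence $r_-^2\dot\Theta=-(\mathcal G_--\gamma^2\mathcal G_+)<0$ by Lemmas \ref{lem:outer} and \ref{lem:inner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spectrum}]
By Lemma \ref{lem:real} it suffices to count the $k\in[-1,\infty)$ with $\Theta(k)\in\pi\mathbb Z$. By Lemma \ref{lem:cross}, each level $m\pi$ is attained at most once, and then $\Theta>m\pi$ to the left and $\Theta<m\pi$ to the right. Since $\Theta(0)=n\pi$, we have $\Theta(1)<n\pi<\Theta(-1)$. The identity $\Theta(-1)=\Theta(1)+\pi$ improves this to
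\begin{equation}\label{eq:window}
(n-1)\pi<\Theta(1)<n\pi<\Theta(-1)<(n+1)\pi .
\end{equation}
Therefore no level above $n\pi$ is attained. As $\Theta\in(-\pi,0)$ for large $k$, no negative level is attained, and each of $0,\pi,\dots,(n-1)\pi$ is attained exactly once, at some $k>1$. At all these points, and at $k=0$, we have $\dot{\mathcal W}=\pm r_-r_+\dot\Theta\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:unique}}

Existence is proved in \cite{Biz00}. For uniqueness, let $\nu(A)$ be the number of zeros of $f(\cdot\,;A)-\pi/2$ in $(0,\infty)$. These zeros are simple, and $f$ depends continuously on $A$ uniformly on $[0,\infty]$. So $\nu$ is locally constant wherever $\ell(A)\ne\pi/2$.

The derivative $w=\partial_Af$ solves $(s^2w')'=2\cos(2f)w$ with $w\sim x$ at the origin. Gronwall's inequality shows that $w$ is bounded and $|w'|\lesssim xe^{-2x}$ for $x\geq1$, locally uniformly in $A$. Hence $\ell$ is $C^1$, with $\ell'(A)=w(\infty)$.

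Now let $f(\cdot\,;A_0)$ be a profile with nodal number $n$. Then $sw=y_-(\cdot,1)$, and letting $x\to\infty$ in \eqref{eq:W} gives $\mathcal W(1)=-2\ell'(A_0)$. Moreover, $\Theta(1)\in((n-1)\pi,n\pi)$. For $n\geq1$ this is \eqref{eq:window}, and for $n=0$ it follows from Lemma \ref{lem:values} and the first part of Lemma \ref{lem:cross}. Thus
\[ (-1)^n\ell'(A_0)>0 . \]
By Lemma \ref{lem:zero}, for $A$ near $A_0$ the function $\eps$ has exactly $n$ zeros in $\rho<\frac5{27}$, has the sign $(-1)^{n+1}$ at $\rho=\frac5{27}$, and has at most one further zero. For $A\neq A_0$ this further zero is present exactly when $(-1)^n(\ell(A)-\pi/2)>0$, that is, when $A>A_0$. So near $A_0$ we have $\nu(A)=n$ for $A\le A_0$ and $\nu(A)=n+1$ for $A>A_0$.

In view of \eqref{eq:profile}, $\nu$ is nondecreasing on $(0,\infty)$ and increases immediately to the right of every profile. Two different profiles thus have different nodal numbers. \qed

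\section{Nonlinear stability of $f_n$}

\noindent With Theorem \ref{th:spectrum} at hand, Theorem \ref{th:nonlinear} follows from the semigroup method developed in \cite{Don11,DSA}, and used for solutions with an unstable mode in \cite{GS}. We give the argument for completeness. In the variables \eqref{eq:sim}, equation \eqref{eq:u} becomes
\begin{equation}\label{eq:sys}
\partial_\tau\Psi=L_0\Psi+\big(0,\ N(\rho,\Psi_1)\big),\qquad N(\rho,p)=\frac{2\rho p-\sin(2\rho p)}{\rho^3},
\end{equation}
where
\[ L_0\Psi=\big(\Psi_2-\Psi_1-\xi\cdot\nabla\Psi_1,\ \ \Delta\Psi_1-2\Psi_2-\xi\cdot\nabla\Psi_2\big). \]
For $\Phi=\Psi-\Psi^*$ we write this as
\[ \partial_\tau\Phi=L\Phi+\mathcal N(\Phi),\qquad L\Phi=L_0\Phi+\big(0,\ \partial_pN(\rho,\Psi_1^*)\Phi_1\big). \]
The function $N$ is entire in $(\rho^2,p)$, and $H^3(B_1)$ is a Banach algebra. Hence, on the unit ball of $\mathcal H$,
\begin{equation}\label{eq:N}
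\mathcal N(0)=0,\qquad \|\mathcal N(\Phi)-\mathcal N(\widetilde\Phi)\|\lesssim(\|\Phi\|+\|\widetilde\Phi\|)\|\Phi-\widetilde\Phi\| .
\end{equation}

\subsection{The linearized flow}

\begin{lemma}\label{lem:semigroup}
The operator $L$ generates a strongly continuous semigroup $S(\tau)$ on $\mathcal H$. There are $\omega>0$ and a bounded projection $P$ commuting with $S(\tau)$ such that
\[ \|S(\tau)(1-P)\|\lesssim e^{-\omega\tau},\qquad \tau\ge0 . \]
The range of $P$ is spanned by smooth real eigenfunctions $F^0,\dots,F^n$ with $LF^j=\lambda_jF^j$. One may take $F^0=(f_\rho,\ 2f_\rho+\rho f_{\rho\rho})$, where $f=f_n$.
\end{lemma}

\begin{proof}
Extend data in $\mathcal H$ boundedly to radial data in $H^3\times H^2(\R^5)$, solve the free wave equation for $0\leq t<1$, apply \eqref{eq:sim} with $T=1$, and restrict to $B_1$. By finite speed of propagation this defines a strongly continuous semigroup $S_0$. Its generator acts as $L_0$ in the sense of distributions, and its domain contains all smooth radial pairs. By scaling, the $L^2(\R^5)$ norms of $\nabla^2\Psi_1$, $\nabla^3\Psi_1$, $\nabla\Psi_2$ and $\nabla^2\Psi_2$ are $O(e^{-\tau/2})$. The remaining terms of the $\mathcal H$ norm are controlled by $\dot H^2(\R^5)\subset L^{10}$ and $\dot H^1(\R^5)\subset L^{10/3}$. So $\|S_0(\tau)\|\lesssim e^{-\tau/2}$.

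The operator $L-L_0$ is compact. We use the following result from \cite[Section V.3]{EN}. If a generator of an exponentially decaying semigroup is perturbed by a compact operator, then its spectrum in $\Re\lambda\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity. Moreover, the perturbed semigroup decays exponentially on the kernel of the associated Riesz projection $P$.

If $LF=\lambda F$, then $F_2=(\lambda+1+\rho\partial_\rho)F_1$, and $v=\rho F_1$ solves \eqref{eq:mode}. Since $F_1$ is bounded and in $H^3$, Lemma \ref{lem:frob} shows that $v$ is smooth when $\Re\lambda\geq0$. The converse is clear. So the eigenvalues in question are $\lambda_0,\dots,\lambda_n$, and their eigenspaces are one-dimensional.

It remains to exclude $(L-\lambda)G=F$ with $F$ such an eigenfunction. In that case $e^{\lambda\tau}(G+\tau F)$ solves the linearized equation, so $\tilde v=\rho G_1$ satisfies $\mathcal T(\lambda)\tilde v+\partial_\lambda\mathcal T(\lambda)v=0$. Let $v_\pm$ correspond to $y_\pm$, and normalize $v=v_-=\gamma v_+$. Both $\tilde v-\partial_\lambda v_-$ and $\tilde v-\gamma\partial_\lambda v_+$ solve \eqref{eq:mode}. The first is $O(\rho)$ at $0$ and the second is $H^3$ near $1$, so both are multiples of $v$. It follows that $\dot y_--\gamma\dot y_+$ is a multiple of $y_+$. But $\dot{\mathcal W}$ is the Wronskian of $\dot y_--\gamma\dot y_+$ and $y_+$. Hence $\dot{\mathcal W}=0$, which contradicts Theorem \ref{th:spectrum}.
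\end{proof}

\subsection{Proof of Theorem \ref{th:nonlinear}}

On the range of $P$ the semigroup extends to negative times, with $\|S(\tau)P\|\lesssim e^{\tau}$ for $\tau\le0$. For small $G\in\ker P$ consider
\begin{equation}\label{eq:LP}
\Phi(\tau)=S(\tau)G+\int_0^\tau S(\tau-\tau')(1-P)\mathcal N(\Phi(\tau'))\,d\tau'-\int_\tau^\infty S(\tau-\tau')P\mathcal N(\Phi(\tau'))\,d\tau' .
\end{equation}
By \eqref{eq:N} and Lemma \ref{lem:semigroup}, the right-hand side is a contraction on a fixed small ball for the norm $\sup_\tau\|\Phi(\tau)\|$, and also for the norm $\sup_\tau e^{\omega\tau}\|\Phi(\tau)\|$. The fixed point $\Phi_G$ is a mild solution with $\|\Phi_G(\tau)\|\lesssim e^{-\omega\tau}\|G\|$. The map $\Gamma(G)=P\Phi_G(0)$ satisfies
\[ \Gamma(0)=0,\qquad \|\Gamma(G)-\Gamma(\widetilde G)\|\lesssim(\|G\|+\|\widetilde G\|)\|G-\widetilde G\| . \]
Conversely, every bounded global mild solution satisfies \eqref{eq:LP} with $G=(1-P)\Phi(0)$, since otherwise $P\Phi$ would grow exponentially. So, for small $\delta$, a global solution with $\sup_\tau\|\Phi(\tau)\|\le\delta$ obeys
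\begin{equation}\label{eq:cond}
P\Phi(0)=\Gamma\big((1-P)\Phi(0)\big),
\end{equation}
and small data which obey \eqref{eq:cond} give exponentially decaying solutions.

Extend $F^1,\dots,F^n$ to smooth radial pairs on $\overline{B_2}$, and let $\mathcal X_0$ be a closed complement of their span in $\mathcal X$. Write the data as $\Psi^*+h+\sum_{j=1}^n\alpha_jF^j$ with $h\in\mathcal X_0$, and put $\alpha_0=T-1$. The rescaling $R_Th=(Th_1(T\xi),T^2h_2(T\xi))$ maps $\mathcal X$ boundedly to $\mathcal H$ for $|T-1|\le\frac12$, and
\[ \|R_Th-R_{\widetilde T}h\|_{\mathcal H}\lesssim|T-\widetilde T|\,\|h\|_{\mathcal X},\qquad \partial_TR_T\Psi^*|_{T=1}=F^0 . \]
Consequently,
\[ \Phi(0)=R_T\Big(\Psi^*+h+\sum_{j=1}^n\alpha_jF^j\Big)-\Psi^*=\sum_{j=0}^n\alpha_jF^j+R_1h+B(\alpha,h), \]
where $B(0,0)=0$ and $B$ has Lipschitz constant $O(\delta)$ on $\{|\alpha|+\|h\|_{\mathcal X}\le3\delta\}$. Condition \eqref{eq:cond} becomes
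\[ \sum_{j=0}^n\alpha_jF^j=-P\big(R_1h+B(\alpha,h)\big)+\Gamma\big((1-P)(R_1h+B(\alpha,h))\big). \]
If $\delta$ is small and $\|h\|_{\mathcal X}\ll\delta$, this is a fixed point equation for a contraction on $\{|\alpha|\le2\delta\}\subset\R^{n+1}$. It has a unique solution $\alpha(h)$, which is Lipschitz in $h$ and satisfies $|\alpha(h)|\le C\|h\|_{\mathcal X}$.

Choose $\epsilon\ll\delta$. Let $\mathcal U$ be the set of data with $\|h\|_{\mathcal X}<\epsilon$ and $|(\alpha_1,\dots,\alpha_n)|<2C\epsilon$, and let $\Sigma$ be the graph $\alpha_j=\alpha_j(h)$, $1\le j\le n$. Data on $\Sigma$ satisfy \eqref{eq:cond} with $T=1+\alpha_0(h)$, which gives (2) and the decay estimate. If (2) holds, then so does \eqref{eq:cond}, and uniqueness of the fixed point gives $\alpha=\alpha(h)$. The last assertion follows from $(T-t)\partial_ru(t,0)=\Psi_1(\tau,0)$ and $H^3(B_1)\subset C(\overline{B_1})$. \qed

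\appendix
\section{Behavior at the singular points}

\noindent The following facts are standard, cf.~\cite{Biz00}.

\begin{lemma}\label{lem:local}
For each $A\in\R$, equation \eqref{eq:ss} has a unique smooth solution near $\rho=0$ with $f_\rho(0)=A$. It is odd and analytic in $\rho$, and analytic in $A$. If $A>0$ and $f\to\pi/2$ as $\rho\to1$, then $f$ is analytic at $\rho=1$.
\end{lemma}

\begin{proof}
For $p=f/\rho$ the equation reads $(\rho^4p_\rho)_\rho=\rho^4K(\rho^2,p)$, with $K$ analytic for $|\rho|<1$. Its smooth solutions are the continuous solutions of
\[ p(\rho)=A+\int_0^\rho t^{-4}\int_0^t t_1^4K(t_1^2,p(t_1))\,dt_1\,dt . \]
The right-hand side is a contraction on a ball of continuous functions on a short interval, and on a ball of even holomorphic functions on a small disc. This proves the first part.

If $f\to\pi/2$, then $|f'|\le x/s^2$ gives $|\eps|\lesssim xe^{-2x}$ for large $x$. By \eqref{eq:ssx}, $m=s^2f'=\rho^2f_\rho$ has a limit $m(1)$, and
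\[ m(\rho)=m(1)+\int_\rho^1\frac{\sin(2\eps(t))}{1-t^2}\,dt,\qquad \eps(\rho)=-\int_\rho^1\frac{m(t)}{t^2}\,dt . \]
The second equation bounds $\eps/(1-\rho)$ linearly in terms of $m$. So the resulting equation for $m$ is again a contraction, both for continuous functions on a short interval ending at $1$ and for holomorphic functions on a small disc around $1$. The two fixed points coincide.
\end{proof}

\end{document}
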